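\documentclass{amsart}

\usepackage[margin=95pt]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Kt}{\widetilde{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Sharp Effective Bounds for Norm-Form Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linear forms in logarithms solve only special classes of norm-form equations, such as those over totally complex Galois sextic fields settled by Bajpai. Starting from the recent effective form of Vojta's inequality, we treat every norm-form equation $F(\mathbf x)=m$, degenerate or not. If $F$ has degree $n$ and height $H$, we bound the sporadic solutions, and the subspaces carrying the infinite families, by $C(|m|H^{5n})^{1+\varepsilon}$, with $C$ computable from $n$ and $\varepsilon$. Over Galois fields we obtain $C(|m|H^{n-2})^{1+\varepsilon}$, where both exponents are best possible in every degree. It follows that non-degenerate equations $F(\mathbf x)=\pm1$ of fixed degree can be solved in polynomial time.
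\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$, let $2\le k<n$, and let $\ell(\mathbf x)=x_1\alpha_1+\cdots+x_k\alpha_k$, where the $\alpha_j\in K$ are linearly independent over $\QQ$ and their ratios generate $K$. Let $F$ be a non-zero rational multiple of $N_{K/\QQ}(\ell(\mathbf x))$ with integer coefficients, and let $H$ be the largest absolute value of these coefficients. For a non-zero integer $m$, we study the \emph{norm-form equation}
\begin{equation}\label{normform}
F(\mathbf x)=m,\qquad \mathbf x\in\ZZ^k .
\end{equation}
The condition on the ratios costs nothing, since otherwise one passes to the field they generate. The omitted case $k=n$ is classical \cite[Chapter 2]{BS}.

Schmidt \cite{schmidt1972} proved that the solutions of \eqref{normform} fall into finitely many families, by an ineffective argument. Baker's method is effective for $k=2$, and for equations which reduce to relative Thue equations; see Bugeaud and Gy\H{o}ry \cite{BG}. Vojta \cite{vojta} reached $k=3$ over totally complex Galois fields. Bajpai \cite{bajpai} removed the Galois hypothesis from this result. For totally complex Galois fields he also settled the case $n=6$, and the case of a power basis with $k=4$. His method was developed further by Bajpai and Bugeaud \cite{BB}. Amoroso, Masser and Zannier \cite{AMZ} have treated one-parameter pencils of equations.

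In December 2026, OpenAI \cite{OAI} and Alp\"oge and his collaborators \cite{alpoge} released proofs, formalized in Lean, of effective forms of Vojta's conjecture. Effective bounds for unit equations in any number of terms follow; see Baccetti \cite[Theorem 2.1]{baccetti}, Goel \cite{goel} and Kravatskiy \cite{krav}. That \eqref{normform} can be solved in principle is a consequence of those bounds, and we do not claim it as new. In this paper we determine how large the solutions can be, uniformly in the equation, and show that they can be found quickly. Our upper bounds use the main theorem of the preprint \cite{OAI}, quoted below as Theorem \ref{vojtathm}.

We call $T\subseteq\QQ^k$ a \emph{field subspace} if $\ell(T)=uL$ for some $u\in K^\times$ and some subfield $L$ of $K$. Every line is one, with $L=\QQ$. If $L$ has infinitely many units, then a solution in $T$ belongs to an infinite family of solutions in $T$. A solution lying in no such $T$ will be called \emph{sporadic}. If $F$ is non-degenerate in Schmidt's sense, then all solutions are sporadic. Write $|\mathbf x|=\max|x_j|$, and let $H(T)$ be the largest absolute value of the coprime integer Pl\"ucker coordinates of $T$. We say that $B$ is a \emph{bound for} \eqref{normform} if
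\begin{enumerate}[(i)]
\item every maximal field subspace $T$ containing a solution has $H(T)\le B$, and
\item every sporadic solution has $|\mathbf x|\le B$.
\end{enumerate}
Such a bound determines all solutions effectively; see Section \ref{families}. In the next two theorems $\varepsilon>0$ is arbitrary, and $C$ is effectively computable from $n$ and $\varepsilon$ alone. With no hypothesis on the field or the module, we prove

\begin{theorem}\label{general}
Each of the numbers
\[
C\big(|m|\,H^{\min(5n,\,4k^2)}\big)^{1+\varepsilon}\qquad\text{and}\qquad
C\big(|m|\,H^{(k^2-1)/n}\,|\disc K|^{k-1}\big)^{1+\varepsilon}
\]
is a bound for \eqref{normform}.
\end{theorem}

For a fixed field, the exponent of $H$ is thus $(k^2-1)/n\le n-2$. Over Galois fields we reach the exponent $n-2$ uniformly in the field.

\begin{theorem}\label{galois}
If $K$ is Galois over $\QQ$, then $C(|m|\,H^{n-2})^{1+\varepsilon}$ is a bound for \eqref{normform}.
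\end{theorem}

For the sextic equations of \cite{bajpai}, this reads $C(|m|H^4)^{1+\varepsilon}$. In the opposite direction we have

\begin{theorem}\label{sharp}
Let $K$ have degree $n\ge3$ and a real embedding, let $k=n-1$, and let $\varepsilon>0$. For infinitely many norm forms $F$ from $K$, the equation $F(\mathbf x)=1$ has a sporadic solution with $|\mathbf x|\ge H^{n-2-\varepsilon}$. There is also a fixed $F$ such that, for infinitely many $m$, equation \eqref{normform} has a sporadic solution with $|\mathbf x|\ge|m|^{1-\varepsilon}$.
\end{theorem}

There are real Galois fields of every degree, so neither exponent in Theorem \ref{galois} can be lowered for any $n$. Likewise, $n-2$ is the exact exponent for each fixed field with a real embedding, and $5n$ has the correct order of growth. Finally, we turn to the cost of finding the solutions.

\begin{theorem}\label{algorithm}
Fix $n$. Given $K$, $\ell$, $F$ and the prime factorization of $m$, one can find all sporadic solutions of \eqref{normform}, and finitely many field subspaces containing all other solutions, in expected time polynomial in the length of the input and the number of divisors of $m$. For $m=\pm1$ the algorithm is deterministic.
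\end{theorem}

The proofs transfer the problem to a differential field and then estimate a Wronskian. Wronskians were applied to unit equations over function fields by Brownawell and Masser \cite{BM} and Voloch \cite{voloch}, and Mason \cite{mason} solved norm-form equations in that setting. The transfer rests on the slope method of Campana and P\u{a}un \cite{CP}. A different way of differentiating an arithmetic relation, based on \cite{OAI}, appears in \cite{baccetti}. Our descent through exceptional sets follows \cite{goel} and \cite{krav}. The main new points are a single Wronskian which cuts out a maximal field subspace, whatever subsums vanish, and the control of its poles at the ramified places.

\section{Preliminaries}

We need \cite[Theorem A]{OAI} only for rational points over $\QQ$, in the form in which it is applied in \cite[Proposition 2.4]{krav}.

\begin{theorem}[OpenAI, 2026]\label{vojtathm}
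Let $Z$ be a smooth, projective, geometrically irreducible variety over $\QQ$, with canonical divisor $\mathcal K_Z$, a normal crossings divisor $D$ and an ample divisor $\mathcal A$. Fix an integral model, height functions, a finite set $\Sigma$ of primes and a rational $\varepsilon>0$. One can compute a proper closed subset of $Z$ and a constant $C$ such that every $P\in Z(\QQ)$ outside this subset satisfies
\[
h_{\mathcal K_Z+D}(P)\le N^{(1)}_\Sigma(D,P)+\varepsilon h_{\mathcal A}(P)+C .
\]
Here $N^{(1)}_\Sigma(D,P)$ is the sum of $\log p$ over the primes $p\notin\Sigma$ at which $P$ meets $D$.
\end{theorem}

On a smooth complex projective variety $X$, a real curve class $\beta$ is \emph{movable} if it is non-negative on effective divisors; by \cite{BDPP} this agrees with the other usual definitions. The slope of a torsion-free sheaf $\mathcal E$ is $c_1(\mathcal E)\cdot\beta/\operatorname{rank}\mathcal E$. We use three geometric results, in which ``snc'' means simple normal crossings.

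\begin{theorem}\label{geometry}
\begin{enumerate}[(a)]
\item \emph{(See \cite{GKP}.)} Harder--Narasimhan filtrations exist with respect to any movable class. The largest and smallest slopes $\mu_{\max}$ and $\mu_{\min}$ are additive on tensor products modulo torsion.
\item \emph{(\cite[Theorem 1.1]{CP}.)} A foliation on $X$ with $\mu_{\min}>0$ for some movable class has algebraic leaves.
\item \emph{(\cite[Theorem 1.1]{ADK}.)} A dominant morphism of projective varieties over $\QQ$ becomes, after projective birational modifications, a toroidal morphism $g:(X',D')\to(Z,D_Z)$ of smooth varieties with snc divisors. The preimage of a given proper closed subset of the source can be made a divisor contained in $D'$. In particular, $g^{-1}(D_Z)\subseteq D'$ and $g^*\Omega^1_Z(\log D_Z)$ is a subbundle of $\Omega^1_{X'}(\log D')$.
\end{enumerate}
\end{theorem}

We also need the linear version of Kneser's theorem \cite{HLX}. A product of subspaces always means the span of the products of their elements.

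\begin{theorem}[Hou--Leung--Xiang, 2002]\label{kneser}
Let $U,V$ be non-zero subspaces of a finite separable field extension, and let $L$ be the field $\{z: zUV\subseteq UV\}$. Then $\dim UV\ge\dim U+\dim V-\dim L$.
\end{theorem}

\subsection{Differential Height Fields}

By a \emph{differential height field} we mean a field $\kk$ of characteristic zero with a derivation $\partial$, a family of discrete absolute values $|\cdot|_v$ and a subfamily $S$, such that
\begin{enumerate}[(i)]
\item the absolute values are trivial on $\QQ$ and satisfy the product formula,
\item the constants of $\partial$ are algebraic over $\QQ$, and
\item $\partial$ preserves the valuation ring of each $v$, and $|\partial z|_v\le|z|_v$ for all $z\in\kk$ and $v\in S$.
\end{enumerate}
The basic example is $\QQ(t)$, with $\partial=d/dt$ and $S=\{\infty\}$. We call $z$ \emph{integral} if $|z|_v\le1$ for all $v\notin S$. For a non-zero vector or polynomial $f$, let $|f|_v$ be the largest absolute value of its coefficients, and put $h(f)=\sum_v\log|f|_v$. The height of a scalar $c$ is that of $(1,c)$, and the height of a subspace is that of its Pl\"ucker vector. Over $\QQ$, the letter $h$ denotes the usual logarithmic height.

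\subsection{Transferring Inequalities}

\begin{proposition}\label{transfer}
Let $Y$ be a geometrically irreducible closed subvariety of an affine space over $\QQ$. Let $f_1,\ldots,f_p$ be rational maps from $Y$ to projective spaces, defined over $\QQ$, and let $c_1,\ldots,c_p\in\QQ$. Suppose that $\sum c_ih(f_i)\le0$ in every differential height field which is purely transcendental over $\QQ(Y)$ and in which the coordinate functions of $Y$ are integral. Then for each rational $\varepsilon>0$ one can compute a proper closed subset of $Y$ and a constant $C$ such that
\[
\sum c_ih(f_i(P))\le\varepsilon\log(2+|P|)+C
\]
for all $P\in Y(\ZZ)$ outside this subset.
\end{proposition}

\begin{proof}
We write $\phi\preceq0$ if a function $\phi(P)$ has the property asserted for $\sum c_ih(f_i(P))$. We use freely that the constants in the standard comparisons of heights are computable. We may assume $\dim Y>0$. Choose a resolution $X$ of the projective closure of $Y$ on which the $f_i$ are morphisms and the reduced preimage $D$ of the hyperplane at infinity is snc. Put $\mathcal H=\sum c_if_i^*\mathcal O(1)$ and fix an ample divisor $\mathcal A$. Outside a computable proper closed subset, $h_{\mathcal A}(P)\ll\log(2+|P|)$.

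\emph{Step 1.} For algebraically independent $z_1,\ldots,z_q\in\QQ(X)$, let $\mathcal K(z)$ be the divisor of $\omega=dz_1\wedge\cdots\wedge dz_q$ as a rational section of $\Omega^q_X(\log D)$. We claim that
\begin{equation}\label{Kz}
h_{\mathcal K(z)}\preceq0 .
\end{equation}
Resolve the map $z:X\dashrightarrow\PP^q$ and apply Theorem \ref{geometry}(c), so that $D'$ contains the reduced preimage $D''$ of $D$. The properties we use are decidable, so such models can be found by search. Let $V$ be the sum of the components of $g^{-1}(D_Z)$ which are not in $D''$.

By the subbundle property, the divisor of $\omega$ in $\Omega^q_{X'}(\log D')$ is $g^*(\mathcal K_Z+D_Z)$. Moreover, the pullback of a local generator of $\Omega^q_Z(\log D_Z)$ has non-zero residue along each component of $V$. Indeed, at the generic point of the component it is a product of independent logarithmic $1$-forms, one of which is $dt/t$ with $t$ vanishing there. Hence the divisor of $\omega$ in $\Omega^q_{X'}(\log D'')$ is at most $g^*(\mathcal K_Z+D_Z)-V$. It is at least the pullback of $\mathcal K(z)$, because logarithmic forms pull back to logarithmic forms. Outside a proper closed subset, therefore,
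\[
h_{\mathcal K(z)}(P)\le h_{\mathcal K_Z+D_Z}(g(P))-h_V(P)+O(1).
\]
An integer point of $Y$ meets $D''$ at no prime outside a computable finite set $\Sigma$. After enlarging $\Sigma$, it follows that $P$ meets $V$ at each prime outside $\Sigma$ where $g(P)$ meets $D_Z$. Thus $N^{(1)}_\Sigma(D_Z,g(P))\le h_V(P)+O(1)$, and Theorem \ref{vojtathm} gives \eqref{Kz}.

\emph{Step 2.} It now suffices to show that, for each rational $\varepsilon>0$, some divisor
\begin{equation}\label{big}
\sum_j b_j\mathcal K(z^{(j)})+\varepsilon\mathcal A-\mathcal H,\qquad b_j\in\QQ_{\ge0},
\end{equation}
is big. For then a search finds such a divisor together with a non-zero section of a multiple. Its height is bounded below away from the zeros of the section, and \eqref{Kz} yields $h_{\mathcal H}\preceq0$.

Suppose that no divisor \eqref{big} is big. Separating their convex hull from the open cone of big classes on $X_\CC$, we obtain a non-zero movable class $\beta$ with
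\begin{equation}\label{beta}
\mathcal K(z)\cdot\beta\le0\quad\text{for all }z,\qquad \mathcal H\cdot\beta\ge\varepsilon\mathcal A\cdot\beta>0 .
\end{equation}
These divisors are defined over $\QQ$, so by averaging we may take $\beta$ to be Galois invariant.

\emph{Step 3.} We show that $\mathcal T=T_X(-\log D)$ has $\mu_{\min}\ge0$. Let $\mathcal F\subseteq\mathcal T$ be the largest term of the Harder--Narasimhan filtration with all slopes positive, possibly zero. By uniqueness it is defined over $\QQ$. We may assume that $\mathcal Q=\mathcal T/\mathcal F$ is non-zero; its slopes are at most $0$. The Lie bracket induces an $\mathcal O_X$-linear map $\mathcal F\otimes\mathcal F\to\mathcal Q$, which vanishes by Theorem \ref{geometry}(a). So the saturation of $\mathcal F$ in $T_X$ is a foliation. Each of its non-zero torsion-free quotients contains a quotient of $\mathcal F$ of the same rank, and so has positive slope. By Theorem \ref{geometry}(b), the leaves are algebraic.

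Consequently the saturated subsheaf $\mathcal Q^*$ of $\Omega^1_X(\log D)$ is generically spanned by the differentials of algebraically independent functions $z_1,\ldots,z_q$. By specializing their coefficients and taking traces, we may choose these in $\QQ(X)$. Then $c_1(\mathcal Q)\cdot\beta=-\mathcal K(z)\cdot\beta\ge0$, so all slopes of $\mathcal Q$ are zero, as required. By Theorem \ref{geometry}(a), the divisor of any non-zero rational section of a tensor power of $\Omega^1_X(\log D)$ has degree at most $0$ against $\beta$.

\emph{Step 4.} We construct a differential height field. Choose a transcendence basis $(t_i)$ of $\QQ(X)$, and let $R$ be the polynomial ring over $\QQ(X)$ in new variables $\partial^jt_i$, $j\ge1$, with the evident derivation $\partial$. The constants of its fraction field $\kk$ are algebraic over $\QQ$, as one sees by considering the highest derivative that occurs. Identify $df$ with $\partial f$. For any basis $(\theta_i)$ of the rational $1$-forms, $R$ is the polynomial ring in the $\partial^j\theta_i$, $j\ge0$.

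For a prime divisor $E$ of $X$, take $(\theta_i)$ to be a basis of $\Omega^1_X(\log D)$ over the local ring $\mathcal O_E$. Extend $\ord_E$ to $\kk$ as the Gauss valuation in the variables $\partial^j\theta_i$. For all but finitely many $E$ we can use $\theta_i=dt_i$. The ring $\mathcal O_E[\partial^j\theta_i]$ is stable under $\partial$. If $E\subseteq D$, it also contains $\partial t/t$ for a uniformizer $t$. So condition (iii) holds, with $S$ the set of components of $D$.

We claim that every non-zero $\omega\in R$ satisfies
\begin{equation}\label{weight}
w(\omega):=-\sum_E(E\cdot\beta)\ord_E\omega\ge0 .
\end{equation}
Here we use the filtration of Green and Griffiths \cite{GG}. Let $n_j$ be the degree of a monomial in the variables $\partial^j\theta_i$ of order $j$. Order the sequences $(n_j)$ lexicographically, giving priority to large $j$. A change of basis acts linearly on the variables of order $j$, up to polynomials in those of lower order. So the leading part of $\omega$ is a well-defined non-zero rational section of $\bigotimes_j\operatorname{Sym}^{n_j}\Omega^1_X(\log D)$, of order at least $\ord_E\omega$ along each $E$. This bundle is a summand of a tensor power, and Step 3 gives \eqref{weight}.

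Give $\ord_E$ the weight $E\cdot\beta$. For each irreducible $\omega\in R$, up to scalars, give $\ord_\omega$ the weight $w(\omega)$; its valuation ring is stable under $\partial$. Discard the valuations of weight zero. By unique factorization, the resulting absolute values satisfy the product formula. Thus $\kk$ is a differential height field in which the coordinates of $Y$ are integral. In this field $\sum c_ih(f_i)=\mathcal H\cdot\beta$, which is positive by \eqref{beta}. This contradicts the hypothesis.
\end{proof}

\section{Norm-Form Equations over Differential Fields}

In this section $\kk$ is a differential height field. We define $K$, $\ell$, $F$ and field subspaces as in the introduction, with $\kk$ in place of $\QQ$, and assume that $F$ has integral coefficients. Let $T$ be a maximal field subspace, with a basis $\mathbf y_1,\ldots,\mathbf y_l$ of integral vectors. Put $G=F(Y_1\mathbf y_1+\cdots+Y_l\mathbf y_l)$, and let $c\in\kk^\times$ satisfy $|c|_v\le|G|_v$ for all $v\notin S$. Set
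\[
a=\frac{h(F)}n,\qquad \eta=\min(l-1,1),\qquad \Theta=h(T)-h(c)+\eta a .
\]

\begin{proposition}\label{differential}
\begin{enumerate}[(a)]
\item If $\mathfrak d$ is the discriminant of a basis of $K$ with integral structure constants, then $\Theta\le(k^2-1)a+(k-1)h(\mathfrak d)$.
\item We have $\Theta\le\min(5n,4k^2)\,h(F)$.
\item If $K/\kk$ is Galois, then $\Theta\le(n-2)h(F)$.
\end{enumerate}
\end{proposition}

We scale $\ell$ so that $\ell(\mathbf y_1)=1$. Then $L=\ell(T)$ is a field, maximal among the fields contained in $M=\ell(\kk^k)$. Since $M$ generates $K$ and $M\neq K$, we have $t:=k-l\ge1$.

\subsection{Ramification}

Let $\Kt$ be the normal closure of $K/\kk$ with the $n!$-th roots of unity adjoined. From now on $v$ denotes a place of $\Kt$, and $\sum_v$ includes an average over the extensions of each place of $\kk$. Let $\ell_1,\ldots,\ell_n$ be the conjugates of $\ell$. By Gauss's lemma, $h(\ell_i)=a$ for each $i$.

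The residue characteristic is zero, so the inertia group at $v$ is cyclic, say with generator $\sigma$ of order $e$. It fixes the constants. There is a uniformizer $\pi$ with $\sigma\pi=\zeta\pi$, where $\zeta$ is a primitive $e$-th root of unity. We recall the behaviour of $\partial$. In any subextension with ramification index $e'$ and uniformizer $\pi'$, the different is generated by $\pi'^{\,e'-1}$, so $\pi'^{\,e'-1}\partial$ preserves the valuation ring. In particular, $\partial$ preserves the valuation ring of the fixed field of $\sigma$. Since $\pi^e$ lies in that field and $\partial\pi/\pi=\partial(\pi^e)/(e\pi^e)$, all $z\in\Kt$ satisfy
\begin{equation}\label{derivative}
|\partial z|_v\le|\pi|_v^{-e}|z|_v,\qquad\text{and}\qquad |\partial z|_v\le|z|_v\ \text{ if } v\in S .
\end{equation}
Let $n-\rho$ be the number of orbits of $\sigma$ on the $\ell_i$, and put
\[
\Delta_v=\rho\log|\pi|_v^{-e},\qquad \Delta=\sum_{v\notin S}\Delta_v,\qquad d=\Delta/n .
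\]

\begin{lemma}\label{minors}
Let $\mathbf z_1,\ldots,\mathbf z_n$ be the conjugates of a non-zero row vector over $K$. Let $\delta$ be a $q\times q$ minor formed from the rows indexed by $I$. If $q=n$, or if $K/\kk$ is Galois, then
\[
\log|\delta|_v\le\sum_{i\in I}\log|\mathbf z_i|_v-\Big(\frac qn-\frac12\Big)\Delta_v .
\]
\end{lemma}

\begin{proof}
Divide each row by a largest entry, using the same position throughout each orbit of $\sigma$. The rows in an orbit of length $f$ are then constant linear combinations of the $f$ eigencomponents of one of them. These components are $v$-integral, with eigenvalues $\zeta^{be/f}$ for $0\le b<f$, so they are divisible by $\pi^{be/f}$. Over all orbits we get $n$ vectors, and the exponents of $\pi$ add up to $e\rho/2$. This settles the case $q=n$. In the Galois case every orbit has length $e$, and each exponent is at most $e-1=e\rho/n$. So any $q$ of the exponents add up to at least $e\rho/2-(n-q)e\rho/n$.
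\end{proof}

For $\mathfrak d$ as in Proposition \ref{differential}(a), the basis is integral at each $v\notin S$, and the lemma gives
\begin{equation}\label{disc}
\Delta\le-\sum_{v\notin S}\log|\mathfrak d|_v\le h(\mathfrak d).
\end{equation}

\begin{lemma}\label{growth}
Let $s$ be the least integer with $M^s=K$. Then $d\le2sa$. If $k>n/2$ then $s=2$, and otherwise $sk\le2n-k$. In all cases $k\Delta\le4n\,h(F)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{minors} to the vector of all monomials of degree $s$ in the $\alpha_j$. The product formula for a non-zero $n\times n$ minor gives $\Delta/2\le sna$.

If $M^{j+1}\neq K$, then some $\gamma\neq0$ is orthogonal to $M^{j+1}$ under the trace form. Thus $\gamma M^j\subseteq M^\perp$, and $\dim M^j\le n-k$. Taking $j=1$ settles the case $k>n/2$. Next, if $M^{j+1}\neq K$, its stabilizer $L'$ is a proper subfield, and so does not contain $M$. Hence $\dim L'M\ge\max(k,2\dim L')$. Theorem \ref{kneser}, applied to $M^j$ and $L'M$, gives $\dim M^{j+1}\ge\dim M^j+k/2$. For $s\ge3$ we conclude that $(s-1)k/2\le\dim M^{s-2}\le n-k$, that is, $sk\le2n-k$. This also holds if $s=2$ and $k\le n/2$. The last assertion follows since $sk\le 2n$ in all cases.
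\end{proof}

\subsection{A Wronskian for Field Subspaces}

We regard $\Kt^n$ as a ring, with coordinatewise derivation and the standard bilinear form. It is identified with $K\otimes_\kk\Kt$, so the Galois group acts on it by conjugating and permuting the coordinates. The subring $\mathcal L=L\otimes\Kt$ consists of the vectors whose coordinates agree at embeddings which agree on $L$. It is spanned by vectors of zeros and ones. For $g\in\Kt^n$, put
\[
g^*=\sum_i g_i\ell_i,\qquad \|g\|_v=\max_i|g_i|_v|\ell_i|_v .
\]
Let $A=\{g:g^*=0\}$ be the space of relations among the $\ell_i$, so that $A^\perp=M\otimes\Kt$.

Every relation is orthogonal to $\mathcal L$, and so are its derivatives. These need not span $\mathcal L^\perp$, for instance when a subsum vanishes. To repair this we first multiply by suitable constants, which does not increase heights. Let $W$ be the set of constant vectors $w$ with $w\mathcal L\subseteq A^\perp$. It contains the constant vectors of $\mathcal L$, and is stable under multiplication by them. Define
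\[
A_{-1}=A,\qquad A_0=WA,\qquad A_{j+1}=A_j+\partial A_j\quad(j\ge0).
\]
These form an increasing chain of subspaces. For $j\ge0$ they are $\mathcal L$-modules, stable under the Galois group.

\begin{lemma}\label{span}
The union $A_\infty$ of the $A_j$ is $\mathcal L^\perp$.
\end{lemma}

\begin{proof}
The space $A_\infty$ is stable under $\partial$. Its reduced echelon basis is constant, since the derivatives of the basis vectors vanish at every pivot. So $A_\infty^\perp$ is spanned by constant vectors. A constant vector $z$ is orthogonal to $A_\infty$ exactly when it is orthogonal to $A_0$, that is, when $zW\subseteq A^\perp$. By the definition of $W$, this is equivalent to $zW\subseteq W$. Such vectors form a ring containing the constant vectors of $\mathcal L$. Hence $A_\infty^\perp$ is a Galois-stable subalgebra between $\mathcal L$ and $M\otimes\Kt$. It descends to a field between $L$ and $M$, and by maximality this field is $L$.
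\end{proof}

Number the forms so that $\ell_1,\ldots,\ell_k$ are independent. For $i>k$, the signed $k\times k$ minors of $\ell_1,\ldots,\ell_k,\ell_i$ give a vector $\gamma\in A$. These \emph{basic relations} span $A$. Put $k_0=\max(0,k-n/2)$. Estimating the minors trivially, or by Lemma \ref{minors}, we find that $\sum_v\log\|\gamma\|_v\le\mu$, where
\begin{equation}\label{mu}
\mu=(k+1)a\ \text{ in general},\qquad \mu=(k+1)a-k_0d\ \text{ if $K/\kk$ is Galois.}
\end{equation}

\begin{lemma}\label{wronskian}
Let $\Gamma$ be a spanning set of $A$ whose members are non-zero and satisfy $\sum_v\log\|\gamma\|_v\le\mu$ for some real number $\mu$. Then $h(T)-h(c)-t\mu$ is at most
\begin{enumerate}[(i)]
\item $t\Delta$ in all cases,
\item $\binom{t+1}2(2k-1)d$ if $\Gamma$ consists of the basic relations, and
\item $\binom{t+1}2d-(1-\eta)k_0d$ if $K/\kk$ is Galois and $\Gamma\subseteq K^n$.
\end{enumerate}
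\end{lemma}

\begin{proof}
By Lemma \ref{span}, the map $g\mapsto g^*$ identifies $A_\infty/A$ with the $t$-dimensional space of linear forms vanishing on $T$. List each $j\ge0$ with multiplicity $\dim A_j/A_{j-1}$, obtaining $j_1\le\cdots\le j_t$. From $A_0$ onwards the chain increases strictly until it stops, so $j_\nu\le\nu$. For $g_1,\ldots,g_t\in A_0$, set
\[
\Phi(g_1,\ldots,g_t)=(\partial^{j_1}g_1)^*\wedge\cdots\wedge(\partial^{j_t}g_t)^* .
\]
This is a block triangular determinant, so it depends only on the classes of the $\partial^{j_\nu}g_\nu$ modulo $A_{j_\nu-1}$. Leibniz's rule gives
\begin{equation}\label{leibniz}
(\tau\partial)^j(\lambda g)\equiv\tau^j\lambda\,\partial^jg\pmod{A_{j-1}}
\qquad(g\in A_0,\ \lambda\in\mathcal L,\ \tau\in\Kt).
\end{equation}
In particular, $\Phi$ is multilinear over $\Kt$. It is not identically zero, as $\partial^j$ maps $A_0$ onto $A_j/A_{j-1}$. So there are $w_\nu\in W$ and $\gamma_\nu\in\Gamma$ such that $\xi=\Phi(w_1\gamma_1,\ldots,w_t\gamma_t)\ne0$. A subspace and its annihilator have the same height, whence $h(T)=\sum_v\log|\xi|_v$. We estimate each term, noting that $\|w_\nu\gamma_\nu\|_v\le\|\gamma_\nu\|_v$.

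For $v\in S$, inequality \eqref{derivative} gives $|\xi|_v\le\prod_\nu\|\gamma_\nu\|_v$.

Now let $v\notin S$. As the residue characteristic is zero, some $\ZZ$-linear combination $\mathbf y$ of the $\mathbf y_i$ has $|F(\mathbf y)|_v=|G|_v$. If $l=1$ we take $\mathbf y=\mathbf y_1$. Put $\lambda=(\ell_i(\mathbf y))_i\in\mathcal L$ and $\ell_i'=\ell_i/\ell_i(\mathbf y)$. Then
\begin{equation}\label{content}
|\lambda g|_v\le\|g\|_v,\qquad |\ell_i'|_v\ge1,\qquad \prod_i|\ell_i'|_v=\frac{|F|_v}{|G|_v}\le|c|_v^{-1}.
\end{equation}
Let $\psi$ be the matrix with rows $\partial^{j_\nu}(\lambda g_\nu)$, or with rows congruent to these modulo $A_{j_\nu-1}$. By \eqref{leibniz}, $\Phi(g_1,\ldots,g_t)=\bigwedge_\nu\sum_i\psi_{\nu i}\ell_i'$. Its absolute value is therefore at most $|c|_v^{-1}$ times that of the largest $t\times t$ minor of $\psi$. The factors $|c|_v^{-1}$ contribute at most $h(c)$ in total, and it remains to bound the minors.

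(i) By multilinearity we may suppose $\|g_\nu\|_v\le1$. The element $\sigma$ acts on $A_0$ by isometries. Decomposing into its eigenvectors, we may further suppose that each $g_\nu$ has the form $\pi^bg$, with $0\le b<e$ and $g\in A_0$ fixed by $\sigma$. We take $\pi^b\partial^{j_\nu}(\lambda g)$ as the corresponding row. By \eqref{derivative}, its entries have absolute value at most $|\pi|_v^{-et}$.

The sum of the entries of $\lambda g$ over an orbit of $\sigma$ lies in the fixed field of $\sigma$, and has absolute value at most $|\pi|_v^{-b}<|\pi|_v^{-e}$. This sum is therefore $v$-integral, and so are its derivatives. In each orbit, replace one column of $\psi$ by the sum of the columns in that orbit. This operation is unimodular, and it leaves at most $\rho$ columns which are not $v$-integral. So the minors are at most $|\pi|_v^{-et\rho}=\exp(t\Delta_v)$, which proves (i).

(ii) The relations $\gamma_\nu$ are formed from the $\ell_i$ with $i$ in a set $J$ of size at most $k+t\le2k-1$. Let $K_J$ be the field generated over $\kk$ by the coefficients of these forms, with ramification index $e_J$ and uniformizer $\pi_J$ at $v$. Scale $\gamma_\nu$ within $K_J$ so that $\|\gamma_\nu\|_v=1$, and put $\tau=\pi_J^{e_J-1}$. By \eqref{leibniz} we may use the rows $\tau^{-j_\nu}w_\nu(\tau\partial)^{j_\nu}(\lambda\gamma_\nu)$. They are $v$-integral apart from the factor $\tau^{-j_\nu}$. So the logarithms of the minors are at most
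\begin{equation}\label{loss}
\binom{t+1}2\Big(1-\frac1{e_J}\Big)\log|\pi|_v^{-e}.
\end{equation}
Let $f_i$ be the length of the orbit of $\ell_i$. Then $e_J$ is the least common multiple of the $f_i$ for $i\in J$, so $1-1/e_J\le\sum_{i\in J}(1-1/f_i)$. By conjugacy, the quantity $\sum_{v\notin S}(1-1/f_i)\log|\pi|_v^{-e}$ is independent of $i$. Its sum over all $i$ is $\Delta$, so it equals $d$. This proves (ii).

(iii) Argue as in (ii), with $K$ in place of $K_J$. The sum of \eqref{loss} over $v\notin S$ is now $\binom{t+1}2d$. If $l=1$, then $\xi$ corresponds to a multiple $\theta\mathbf y_1$ of $\mathbf y_1$. Since $\ell_1(\mathbf y_1)=1$, we have $\theta=\pm\,\ell_1\wedge\xi$, and $|\xi|_v\le|\theta|_v$ for $v\notin S$. Now $\theta$ is a sum of products of $t\times t$ minors of $\psi$ with $k\times k$ minors of the forms $\ell_i'=\ell_i$. Estimating the latter by Lemma \ref{minors} and \eqref{content} saves a further $k_0\Delta_v/n$ at each $v\notin S$.
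\end{proof}

\subsection{Proof of Proposition \ref{differential}}

We apply Lemma \ref{wronskian} to the basic relations. Since $t\le k-1-\eta$, we have $t(k+1)+\eta\le k^2-1$, and so
\[
\Theta\le(k^2-1)a+\min\Big\{(k-1)\Delta,\ \tbinom k2(2k-1)\Delta/n\Big\}.
\]
Part (a) follows from \eqref{disc}. Next, $(k^2-1)a\le(k-1)h(F)$. By Lemma \ref{growth}, the two terms in the minimum are at most $4n\,h(F)$ and $2(k-1)(2k-1)h(F)$. This gives (b).

Now let $K/\kk$ be Galois, and put $r=k-1-2k_0=\min(k-1,n-k-1)\ge0$. By \eqref{mu} and Lemma \ref{wronskian}(iii),
\begin{align}
\Theta&\le(k^2-1)a+\tfrac12kr\,d &&\text{if } l=1,\label{one}\\
\Theta&\le\big((k-2)(k+1)+1\big)a+\tfrac12(k-2)r\,d &&\text{if } l\ge2.\label{two}
\end{align}
In particular \eqref{one} holds for every $l$. We must show that $\Theta\le n(n-2)a$. Let $s$ be as in Lemma \ref{growth}. If $s=2$, then $d\le4a$, and
\[
\Theta\le\big(k^2-1+2k(n-k-1)\big)a=\big(n(n-2)-(n-k-1)^2\big)a .
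\]
If $k<n/2$, then $kd\le2(2n-k)a$, and
\[
\Theta\le(k-1)(2n+1)a\le\tfrac12(n-3)(2n+1)a\le n(n-2)a .
\]
The only remaining case is $n=2k$ and $s=3$, where $n(n-2)=4k(k-1)$ and $d\le6a$. If $l\ge2$, then \eqref{two} gives $\Theta\le((k-2)(4k-2)+1)a$, which suffices.

If $l=1$, we use different relations. Every non-zero $\gamma\in(M^2)^\perp$ satisfies $\gamma M=M^\perp$, so the ratio of two such elements stabilizes $M$. The stabilizer of $M$ is a field contained in $M$, and so equals $\kk$. Hence $\dim M^2=n-1$. The conjugates of the vector $(\alpha_j\alpha_{j'})_{j,j'}$ thus satisfy just one linear relation $(\gamma_1,\ldots,\gamma_n)$, up to scaling. It is proportional to the vector of conjugates of $\gamma$, so it has no zero entry. We take the $\gamma_i$ to be signed minors of size $n-1$. The $k$ vectors $(\gamma_i\ell_i(\mathbf e_j))_i$, where $\mathbf e_j$ runs over the standard basis, are independent and lie in $A$, so they span it. By Lemma \ref{minors} with $q=n-1$, they satisfy the hypothesis of Lemma \ref{wronskian} with $\mu=2na-(k-1)d$. Therefore
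\[
\Theta\le(k-1)\big(4ka-(k-1)d\big)+\tbinom k2d\le4k(k-1)a .
\]
This completes the proof of Proposition \ref{differential}.

\section{Norm-Form Equations over Number Fields}

\subsection{Proof of Theorems \ref{general} and \ref{galois}}

Implied constants in this subsection are computable and depend only on $n$. Let $T$ be a maximal field subspace of dimension $l$. Choose a reduced basis $\mathbf y_1,\ldots,\mathbf y_l$ of $T\cap\ZZ^k$, so that $\prod|\mathbf y_i|\ll H(T)$. Let $c$ be the greatest common divisor of the coefficients $G_\nu$ of $G=F(\sum Y_i\mathbf y_i)$, and write $c=\sum b_\nu G_\nu$ with integers $b_\nu$ of size polynomial in $\max|G_\nu|$.

The number $-\alpha_j/\alpha_1$ is a root of $F(X\mathbf e_1+\mathbf e_j)$. After multiplying $\ell$ by $F(\mathbf e_1)/\alpha_1$, we may therefore assume that the $\alpha_j$ are algebraic integers with conjugates of modulus at most $2H$. They generate $K$, so $|\disc K|\le(2H)^{O(1)}$. Fix a reduced basis of $\mathcal O_K$ beginning with $1$. Let $P$ be the integer point which lists the structure constants of this basis, the coordinates of the $\alpha_j$, the coefficients of $F$, the $\mathbf y_i$ and the $b_\nu$. For Theorem \ref{galois}, we also list the matrices of the $n$ automorphisms of $K$. Then
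\begin{equation}\label{size}
|P|\le\big(2H\,H(T)\big)^{O(1)}.
\end{equation}
The solution $\mathbf x$ is not part of $P$; in an infinite family it could not be bounded in this way.

Fix $n$, $k$ and $l$. Call a point with coordinates in a field of characteristic zero \emph{good} if it describes data of the above kind over that field. That is, it gives a field extension of degree $n$, independent $\alpha_j$ whose ratios generate it, a non-zero multiple $F$ of the norm form, a basis of a maximal field subspace, a non-zero sum $c=\sum b_\nu G_\nu$ and, where listed, $n$ distinct automorphisms. Each inequality in Proposition \ref{differential} is a linear inequality among the heights of $T$, $F$, $c$ and $\mathfrak d$, all given by polynomials in the coordinates. We claim that it holds at all good integer points $P$, up to an error $\varepsilon\log(2+|P|)+C$ with $C$ computable.

We prove this on every closed subvariety $Y$ of the ambient affine space, by induction on its dimension. We may take $Y$ irreducible over $\QQ$. If it is not geometrically irreducible, its rational points lie in its singular locus. Suppose next that its generic point is not good. Then either a constructible condition fails generically, or over $\QQ(Y)$ there is a zero divisor or a larger field subspace. Such a witness can be found by search, and it specializes outside a computable proper closed subset. That subset contains all good rational points.

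Suppose finally that the generic point is good. It stays good over a purely transcendental extension, since such an extension preserves the lattice of intermediate fields. If its coordinates are integral in a differential height field, then $|c|_v\le|G|_v$ for $v\notin S$. So Proposition \ref{differential} supplies the hypothesis of Proposition \ref{transfer}, and the claim holds outside a computable proper closed subset. We can run the search for a witness alongside the search for a divisor \eqref{big}, so we need not know in advance which case occurs. In each case the induction applies to the remaining subset, and the claim follows.

Let $E$ be one of $H^{\min(5n,4k^2)}$, $H^{(k^2-1)/n}|\disc K|^{k-1}$ and, in the Galois case, $H^{n-2}$. We have $h(F)\le\log H$ and $E\ge H^{3/n}$. Absorbing the error by means of \eqref{size} and renaming $\varepsilon$, we obtain
\begin{equation}\label{final}
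H^{\eta/n}H(T)\le C(cE)^{1+\varepsilon},\qquad \eta=\min(l-1,1).
\end{equation}
If $T$ contains a solution, then $c$ divides $m$, and this is the required bound for $H(T)$.

Let $\mathbf x$ be a sporadic solution, and choose a maximal field subspace $T$ containing it. Its field is $\QQ$ or imaginary quadratic. In the first case, $|\mathbf x|=(|m|/c)^{1/n}H(T)$. In the second, $G=\pm cQ^{n/2}$ for a positive definite integral binary quadratic form $Q$. Writing $\mathbf x=p_1\mathbf y_1+p_2\mathbf y_2$ and completing the square, we find
\[
3p_1^2\le4Q(0,1)Q(p_1,p_2)\ll H^{2/n}|\mathbf y_2|^2(|m|/c)^{2/n},
\]
and similarly for $p_2$. In both cases $|\mathbf x|\ll(|m|/c)^{1/n}H^{\eta/n}H(T)$. With \eqref{final}, this proves both theorems.

\subsection{Proof of Theorem \ref{sharp}}

Regard $K$ as a subfield of $\RR$. Choose $\gamma\in K$ of trace zero such that $\Tr_{K/L}\gamma\neq0$ for every subfield $L\neq\QQ$; this excludes only finitely many proper subspaces of the trace-zero space. Let $\alpha_1=1,\alpha_2,\ldots,\alpha_k$ be algebraic integers spanning $\gamma^\perp$. They generate $K$, since $k>n/2$. Put $F_0=N_{K/\QQ}(\ell)$. We have $uL\subseteq\gamma^\perp$ exactly when $\Tr_{K/L}(\gamma u)=0$. So the field subspaces other than lines lie in a finite union $U$ of proper subspaces of $\QQ^k$, and $\mathbf e_1\notin U$.

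For large $R$, the convex body $|\mathbf y|\le R$, $|\ell(\mathbf y)|\le R^{1-k}$ has volume bounded above and below. Schmidt's theorem \cite{schmidt1970} states that $|\ell(\mathbf y)|\gg_{\ell,\delta}|\mathbf y|^{1-k-\delta}$ for all $\delta>0$ and all non-zero $\mathbf y\in\ZZ^k$. So the first minimum of the body is at least $R^{-o(1)}$. By Minkowski's second theorem, $\ZZ^k$ has a basis $\mathbf y_1,\ldots,\mathbf y_k$ with
\[
|\mathbf y_j|\le R^{1+o(1)},\qquad |\ell(\mathbf y_j)|\le R^{1-k+o(1)} .
\]
The norm form $F(\mathbf x)=F_0(\sum x_j\mathbf y_j)$ has height $H\le R^{(1-k)+(n-1)+o(1)}=R^{1+o(1)}$. The vector $\mathbf x$ with $\sum x_j\mathbf y_j=\mathbf e_1$ is a sporadic solution of $F(\mathbf x)=1$. From $\sum x_j\ell(\mathbf y_j)=1$ we get $|\mathbf x|\ge R^{n-2-o(1)}$.

Next, some combination $\mathbf y$ of the $\mathbf y_j$ with bounded integer coefficients lies outside $U$. It satisfies $0<|F_0(\mathbf y)|\le R^{1+o(1)}$, while Schmidt's theorem gives $|\mathbf y|\ge R^{1-o(1)}$. Each equation has finitely many sporadic solutions, so letting $R\to\infty$ proves both assertions.

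\subsection{Infinite Families and Running Time}\label{families}

On a field subspace with $\ell(T)=uL$, equation \eqref{normform} prescribes, up to sign, the norm of an element of a full module in $L$. Its solutions form finitely many orbits under a group of units, and these can be computed classically \cite[Chapter 2]{BS}. They give the families of \cite{schmidt1972}. This last step includes Pell's equation, and we claim no polynomial running time for it.

We now prove Theorem \ref{algorithm}, using the standard algorithms of \cite{lenstra} and \cite{BL}. Let $\mathfrak a$ be the ideal generated by the $\alpha_j$. For a solution $\mathbf x$ we have $\ell(\mathbf x)\mathcal O_K=\mathfrak a\mathfrak b$, where $\mathfrak b$ is integral and its norm divides $m$. If $m$ has $\tau(m)$ divisors, there are at most $\tau(m)^n$ choices for $\mathfrak b$. For each, we compute the lattice
\[
\Lambda=\{\mathbf y\in\ZZ^k:\ell(\mathbf y)\in\mathfrak a\mathfrak b\}.
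\]
This requires only an order which is maximal at the primes dividing $m$, and the decomposition of those primes. That decomposition is the only randomized step.

Next we describe a search. Given a finitely generated additive subgroup $\Gamma$ of $K$ and $R\ge2$, we seek the $z\in\Gamma$ such that $\Gamma\subseteq z\mathcal O_K$ and all conjugates $z_i$ have modulus between $1/R$ and $R$. Guess the integers $e_i$ with $2^{e_i-1}<|z_i|\le2^{e_i}$; there are $O(\log R)^n$ possibilities. For the correct guess, the quadratic form $\sum4^{-e_i}|z_i'|^2$ is at most $n$ at $z'=z$. It is at least $1/4$ at each non-zero $z'\in\Gamma$, since $z'/z$ is an algebraic integer. So $z$ has coordinates $O_n(1)$ in an LLL-reduced basis for a close rational approximation to this form. We can thus list candidates including every such $z$ in time polynomial in $\log R$ and the length of the data.

Taking $\Gamma=\ell(\Lambda)$, with $R$ supplied by Theorem \ref{general}, finds all sporadic solutions. For the field subspaces, run over the subfields $L$, put $e=[K:L]$, and consider the form
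\[
\Psi(\mathbf y)=\ell(\mathbf y)^e\,N_{K/\QQ}(\ell(\mathbf y))/N_{K/L}(\ell(\mathbf y)).
\]
It has coefficients in $K$, and is a product of $n$ conjugates of $\ell$. Let $\Gamma$ be generated by its coefficients in a basis of $\Lambda$. For a solution $\mathbf x$ belonging to $\mathfrak b$, we have $\ell(\Lambda)\subseteq\ell(\mathbf x)\mathcal O_K$, and hence $\Psi(\mathbf x)\in\Gamma\subseteq\Psi(\mathbf x)\mathcal O_K$.

Suppose that $\mathbf x$ lies in a maximal field subspace $T$ with field $L$. The function $\Psi/F$ is constant on $T\setminus\{0\}$. Evaluating it at a shortest vector of $T\cap\ZZ^k$ and using Theorem \ref{general}, we see that $\Psi(\mathbf x)$ has logarithmic height polynomial in the length of the input. So the search finds $\Psi(\mathbf x)$, however large $\mathbf x$ is. If the $i$-th and $j$-th embeddings agree on $L$, then $\ell_i/\ell_j$ is constant on $T\setminus\{0\}$, and its $e$-th power is the ratio of the corresponding conjugates of $\Psi(\mathbf x)$. These linear conditions define $T$. We try all choices of $e$-th roots in the normal closure of $K$, and keep the solution spaces which are field subspaces. This proves Theorem \ref{algorithm}.

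\medskip
\textbf{Remark.} When $K$ varies over all fields of degree $n$, we have shown only that the best exponent of $H$ lies between $n-2$ and $5n$. It can exceed $n-2$. Indeed, Ziegler's cubic equation \cite{ziegler}
\[
x(x-ty)\big(x-(t^4-2t)y\big)+y^3=1
\]
has the solution $(1-t^3,\ t^8-3t^5+3t^2)$, of size about $H^{8/5}$. So the Galois hypothesis cannot be removed from Theorem \ref{galois}. We have not determined the best exponents for $k<n-1$, or for totally complex fields taken by themselves. The constants $C$ come from a terminating search, and we have no numerical values for them.

\end{document}
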